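\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cx}{\operatorname{cx}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gtm}{\mathfrak{m}}
\newcommand{\gtq}{\mathfrak{q}}
\newcommand{\veps}{\varepsilon}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\begin{document}

\title[Finiteness of skeletons in characteristic $p$]{The log discrepancy function and finiteness of skeletons in characteristic $p$}
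\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a function field of characteristic $p$, the Cartier operator defines a log discrepancy function on real valuations. For curves it encodes the K\"ahler norm and the different. We prove, in every dimension and without resolution of singularities, that the log canonical places of a log canonical pair of index prime to $p$ are Abhyankar valuations and form a finite union of polyhedral cones. We also prove that the Kontsevich--Soibelman skeleton of a Calabi--Yau variety over a Laurent series field of characteristic $p$ is a non-empty finite polyhedron. As another application, a pair of index prime to $p$ is log canonical if and only if it becomes sub-$F$-pure on a proper birational model.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
All fields in this paper have characteristic $p>0$ and are finite over their subfields of $p$-th powers. Cohen, Temkin and Trushin \cite{CTT} attached a different function to a morphism of Berkovich curves and showed that it detects the skeletons of the morphism. The different is a ratio of two K\"ahler norms, and the underlying phenomenon is that the norm of a differential form decreases away from a finite graph. Their proofs rest on semistable reduction.

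In higher dimensions, neither semistable reduction nor resolution of singularities is known in characteristic $p$. One would therefore like to reverse the logic, and obtain a finite skeleton from the norm of a top form without having a good model. We do this in the two settings where canonical skeletons are most used: log canonical pairs and Calabi--Yau varieties.

\subsection{Known results}

\subsubsection{Residue characteristic zero}
Kontsevich and Soibelman \cite{KS} defined the skeleton of a Calabi--Yau variety over $\mathbf{C}((\pi))$ by an extremal property of its volume form. Musta\c{t}\u{a} and Nicaise \cite{MN} extended the definition to all complete discretely valued fields, and computed the skeleton from a proper model with normal crossings when one exists. Temkin \cite{Temforms} defined K\"ahler seminorms in all dimensions and proved that the maximality locus of a pluricanonical form is piecewise linear in residue characteristic zero. He remarks that this assumption seems unavoidable with the existing technique. The birational counterpart of the skeleton is the dual complex of log canonical places, which is read off from a log resolution, see \cite{dFKX}.

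\subsubsection{Positive characteristic}
Resolution of singularities is known for schemes of dimension at most three \cite{CP}. Beyond that, there is no model on which to locate the extremal valuations. They could a priori fill infinitely many cells, accumulating at higher-dimensional analogues of points of type 4.

\subsubsection{The Cartier operator}
Let $q$ be a power of $p$. A {\em Cartier operator of level $q$} on a field $K$ is a non-zero additive map $\psi\colon K\to K$ with $\psi(a^qb)=a\psi(b)$. For a real valuation $v$ set
$$A_\psi(v)=\frac{1}{q-1}\sup\{v(\gamma)\ |\ \psi(\gamma)=1\}.$$
Let $X$ be a normal variety and $\Delta_0\ge0$ a divisor such that $(q-1)(K_X+\Delta_0)$ is Cartier. Locally on $X$, the divisor $\Delta_0$ corresponds to an operator $\psi$ preserving $\calO_X$. Cascini, Musta\c{t}\u{a} and Schwede observed that $A_\psi$ is the usual log discrepancy on divisorial valuations. Canton \cite{Canton} records this and studies the function on all valuations. On a Berkovich curve, $\exp(-A_\psi)$ is the K\"ahler norm of the form defining $\psi$, so the logarithm of the different is a difference of two such functions. This last fact will not be used.

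\subsection{Main results and outline of the paper}

\subsubsection{Polyhedral sets}
Let $k$ be trivially valued or complete discretely valued, and let $K/k$ be a function field. For a transcendence basis $g$, let $\Sigma_g$ be the set of real valuations on $K$ that extend the valuation of $k$ and are monomial on $k(g)$. A set is {\em polyhedral} if it is a finite union of sets
$$\{v\in\Sigma_g\ |\ v(a_1)\ge0,\dots,v(a_s)\ge 0\},\qquad a_1,\dots,a_s\in K^\times.$$
By a theorem of Ducros \cite{Ducros}, a finite union of sets $\Sigma_g$ has a canonical piecewise linear structure, for which the functions $v\mapsto v(a)$ are piecewise linear. So a compact polyhedral set is a finite polyhedron, and for trivially valued $k$ a polyhedral set is a finite union of polyhedral cones.

\subsubsection{Log canonical pairs}
Let $X$ be a normal variety over an algebraically closed field, and let $\Delta=\Delta_0+cD$. Here $\Delta_0$ is as above, $D$ is an effective Cartier divisor and $c\in\bfQ_{\ge 0}$. For smooth $X$ this covers every effective $\bfQ$-divisor. For $v$ centered on $X$ set $A_{X,\Delta}(v)=A_\psi(v)-c\,v(D)$. The pair is {\em log canonical} if $A_{X,\Delta}\ge0$ on divisorial valuations.

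\begin{theorem}\label{lcth}
If $(X,\Delta)$ is log canonical, then $A_{X,\Delta}\ge 0$ on all real valuations centered on $X$, and the zero locus of $A_{X,\Delta}$ is polyhedral. In particular, every valuation of log discrepancy zero is Abhyankar.
\end{theorem}

Hara and Watanabe \cite{HW} proved that $F$-pure pairs are log canonical. The converse fails, for example for the cone over a supersingular elliptic curve, but it becomes true after a modification.

\begin{theorem}\label{pureth}
The pair $(X,\Delta_0)$ is log canonical if and only if there is a proper birational morphism $Y\to X$, with $Y$ normal, such that $1\in\psi(\calO_{Y,y})$ for all $y\in Y$.
\end{theorem}

The condition says that the crepant pullback of the pair to $Y$ is sub-$F$-pure.

\subsubsection{Calabi--Yau varieties}
Recall from \cite{MN} that $\Sk(X,\omega)$ is the closure of the set of divisorial points at which the weight of $\omega$ is minimal.

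\begin{theorem}\label{cyth}
Let $X$ be a smooth proper variety over $k=\wt k((\pi))$, with $\wt k$ perfect. Let $\omega$ be a nowhere vanishing section of $\omega_X^{\otimes m}$, where $p\nmid m$. Then $\Sk(X,\omega)$ is a non-empty compact polyhedral set. It is the whole locus where the log discrepancy function of $\omega$ is minimal.
\end{theorem}

\subsubsection{The method}
Section~\ref{prelsec} contains preliminaries. In Section~\ref{extsec} we prove that any valuation can be replaced by an Abhyankar one, keeping finitely many values and not increasing $A_\psi$. We write $K$ as a finite extension of a tower of lines and move the point upwards in each line. If this motion is obstructed, the Cartier operator forces the point to have coordinates of bounded degree, which is impossible near a non-Abhyankar point.

In Section~\ref{splitsec} we iterate a non-linear operation of the form $J\mapsto\psi(J^q)$ on ideals. A single Abhyankar minimizer prevents the iterates from tending to zero, and their limit controls all valuations at once. The three theorems are deduced in Section~\ref{mainsec}.

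Several ingredients are borrowed. Reducing a question on valuations to relative curves is the approach of \cite{Kedlaya} and \cite{Teminsep}. The fact that the Cartier operator divides degrees by $p$ is used as in \cite{BMS}. Our dimension count uses valuations in the manner of Okounkov \cite{Okounkov}, and uniform bounds are obtained from ultraproducts as in \cite{vdDS}.

\subsection{What is not proved}
The method does not apply in mixed characteristic. The results of Section~\ref{extsec} hold for arbitrary forms, but our proof of finiteness needs an effective boundary. So it does not cover pluricanonical forms with zeros.

\section{Valued fields and Cartier operators}\label{prelsec}

\subsection{Abhyankar valuations}

\subsubsection{Coordinates}
Valuations are additive and may have any rank. A {\em real} valuation takes values in $\bfR$ and may be trivial. For a valued field $K$, we denote by $\gr K$ the associated graded ring, by $\wt a$ the initial form of $a$, and by $E(K)$ the fraction field of $\gr K$. Elements of $K$ are {\em orthogonal} over a subfield $F$ if their initial forms are linearly independent over $E(F)$.

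Let $K/F$ be a function field of transcendence degree $n$. We call $g_1,\dots,g_n$ {\em coordinates} if their initial forms are algebraically independent over $E(F)$, that is, if the valuation is monomial on $F(g)$. The valuation is {\em Abhyankar} over $F$ if coordinates exist. In this case $E(K)/E(F)$ is a function field. By Abhyankar's inequality, both steps of any tower $F\subseteq L\subseteq K$ are then Abhyankar too.

\subsubsection{Defectless fields}
A valued field $F$ is {\em defectless} if $[L^h:F^h]=[E(L):E(F)]$ for all finite valued extensions $L$, where $h$ denotes henselization. Trivially valued and complete discretely valued fields are defectless. The property passes to ultraproducts and to completions of real-valued fields. By the generalized stability theorem \cite{Kuhlmann}, it passes to Abhyankar function fields.

\begin{lemma}\label{orthlem}
Let $F$ be defectless and let $K=F(t_1,\dots,t_n)$ carry a real valuation that is Abhyankar over $F$. Then every finite-dimensional $F$-subspace $V\subset F[t]$ has an orthogonal basis.
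\end{lemma}
\begin{proof}
Let $g$ be coordinates. The spaces $h^{-1}F[g]_{\le m}$ have orthogonal bases over $F$, and $\wh K$ has an orthogonal basis over $\wh{F(g)}$. So a directed union of finite-dimensional $F$-spaces with orthogonal bases is dense in $\wh K$. Subspaces of these spaces also have orthogonal bases. An Abhyankar point of the analytic affine space is Zariski dense, so $V\otimes_F\wh F$ embeds into $\wh K$. Hence a small perturbation of a basis embeds $V$ isometrically into one of these spaces.
\end{proof}

\subsubsection{The affine line}\label{linesec}
Let $F$ be real-valued. Real valuations on $F(t)$ extending that of $F$ are points of the Berkovich line over $\wh F$. We say that $y$ {\em dominates} $y'$ if $y\le y'$ on $F[t]$. We need three standard facts, see \cite[Chapter 4]{Berk}.

(L1) A non-Abhyankar point dominates no other point of the line.

(L2) Let $z\in F[t]$ be a coordinate of minimal degree at $y$. Non-zero polynomials of smaller degree have initial forms algebraic over $E(F)$. Hence $y(\sum a_lz^l)=\min y(a_lz^l)$ when $\deg a_l<\deg z$.

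(L3) Let $y_\iota\to y$, let $z\in F[t]$ be a coordinate at all these points, and assume $y_\iota(z)<y(z)$. Then $y_\iota$ eventually dominates $y$. Indeed, all the points lie on the finitely many rays from the roots of $z$ to infinity.

\begin{lemma}\label{limitlem}
Let $F_0\subseteq F$, and let $V\subset F[t]$ be a finite-dimensional $F_0$-space with an orthogonal basis at $y$. If $y_\iota\to y$ and $V$ contains a coordinate of $F(t)/F$ at each $y_\iota$, then it contains one at $y$.
\end{lemma}
\begin{proof}
Otherwise the initial forms of an orthogonal basis $e_1,\dots,e_s$ generate a graded field $H$, finite over $\gr F$. Choose finitely many homogeneous relations defining $H$, including the minimal polynomials of the $\wt e_l$, and lift them to $F$. For $y_\iota$ near $y$, each lifted relation evaluated at $e$ still has value greater than its degree. The minimal polynomials force $y_\iota(e_l)=y(e_l)$. The relations then give a graded homomorphism $H\to\gr_{y_\iota}F(t)$, which is injective because $H$ is a graded field. So the basis stays orthogonal, with algebraic initial forms, and $V$ contains no coordinate at $y_\iota$.
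\end{proof}

\subsection{Log discrepancies}

\subsubsection{Witnesses}\label{witsec}
Let $\psi$ be a Cartier operator of level $q$ on $K$. A {\em witness} is an element $\gamma$ with $\psi(\gamma)=1$. It is {\em maximal} for a valuation, of any rank, if no witness has a larger value. If $\psi(a)\ne0$ then $a/\psi(a)^q$ is a witness. Hence $A_\psi(v)\le\alpha$ if and only if
\begin{equation}\label{boundeq}
q\,v(\psi(a))\ge v(a)-(q-1)\alpha\qquad\text{for all }a.
\end{equation}
In particular, $A_\psi$ is lower semicontinuous. If $(e_I)$ is an orthogonal basis of $K$ over $K^q$, then one of the elements $e_I/\psi(e_I)^q$ is a maximal witness.

Every operator of level $q$ has the form $\psi(h\,\cdot)$, and its log discrepancy is $A_\psi-v(h)/(q-1)$. Also $A_{\psi^l}=A_\psi$. Indeed, one inequality follows from (\ref{boundeq}), and the other from the witnesses $\gamma^{1+q+\dots+q^{l-1}}$.

The next lemma is a variant of results of Datta and Smith \cite{DS}, \cite{Datta}.

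\begin{lemma}\label{abhlem}
Let $K$ be a valued function field over a defectless field $F$. The following are equivalent: the valuation is Abhyankar over $F$; the field $K$ has an orthogonal basis over $K^q$; there is a maximal witness.
\end{lemma}
\begin{proof}
An Abhyankar field is defectless, so it has an orthogonal basis over $K^q$, and hence a maximal witness. If $\gamma$ is a maximal witness and $b\ne0$, then $a\mapsto\psi(\gamma a/b)^qb$ is a $K^q$-linear projection onto $K^qb$ that does not decrease values. Splitting off lines one by one gives an orthogonal basis. Finally, suppose that such a basis exists, and set $s=\mathrm{tr.deg.}\,E(K)/E(F)$ and $n=\mathrm{tr.deg.}\,K/F$. Computing with value groups and residue fields, we get
$$q^n[F:F^q]=[K:K^q]=[\Gamma_K:q\Gamma_K]\,[\wt K:\wt K^q]\le q^s[F:F^q].$$
So $s=n$.
\end{proof}

\subsubsection{Reduction}\label{redsec}
Let $\gamma_0$ be a maximal witness for $v$. Sending $\wt a$ to the class of $\psi(a)$ in degree $(v(a)-v(\gamma_0))/q$ defines a Cartier operator $\wt\psi$ on $\gr K$, and so on $E(K)$. Its homogeneous witnesses are the initial forms of the maximal witnesses. Similarly, $a\mapsto\psi(\gamma_0a)$ induces an operator on the residue field. Its witnesses are the residues of $\gamma/\gamma_0$ with $\gamma$ maximal.

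\subsubsection{Adapted algebras}\label{adaptsec}
Let $K/k$ be a function field. A finitely generated $k$-algebra $R$ with fraction field $K$ is {\em adapted} if $\psi(R)\subseteq R$ and there are $e_I,e_I^*\in R$ such that
\begin{equation}\label{dualeq}
a=\sum\nolimits_I\psi(e_I^*a)^qe_I\qquad\text{for all }a\in K.
\end{equation}
Any finitely generated algebra with fraction field $K$ becomes adapted after inverting one element: take dual bases of $K/K^q$ and invert denominators. Further such localizations remain adapted.

If $R$ is adapted, an ideal $\gtq$ with $\psi(\gtq)\subseteq\gtq$ satisfies $\gtq=\gtq^q$, so it is $0$ or $R$. Hence a semivaluation on $R$ satisfying (\ref{boundeq}) is a valuation. It follows that the real valuations with a given restriction to $k$, with $A_\psi\le\alpha$, and with given lower bounds on generators of $R$, form a compact set. Also, if $v\ge0$ on $R$ and $A_\psi(v)\le0$, then the center of $v$ is $\psi$-stable, so $v$ is trivial.

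\subsection{Filtrations}

\subsubsection{Bounded filtrations}
Let $E/\kappa$ be a function field with a Cartier operator $\phi$ of level $p$. Let $S$ be a $\phi$-stable $\kappa$-algebra with fraction field $E$, not necessarily finitely generated. Fix a finitely generated subalgebra $S^0\subseteq S$ and $h\in S^0$ such that $S^0[1/h]$ is adapted.

A {\em filtration} is a map $\nu\colon S\to\bfR\cup\{\infty\}$ such that $\exp(-\nu)$ is a non-archimedean submultiplicative seminorm with $\nu(1)=0$. Set $\bar\nu(a)=\lim\nu(a^l)/l$. We call $\nu$ {\em $\alpha$-bounded} if it satisfies (\ref{boundeq}) on $S$.

\begin{lemma}\label{peaklem}
Let $\nu$ be $\alpha$-bounded, and let $f\in hS$ satisfy $\bar\nu(f)<\infty$. Then there is a real valuation $w$ on $E$ such that $w\ge\nu$ on $S$, $w(f)=\bar\nu(f)$ and $A_\phi(w)\le\alpha$.
\end{lemma}
\begin{proof}
First we show that $\bar\nu$ is $\alpha$-bounded. For $a\in S$ and $r<\bar\nu(a)$ set $\mu(b)=\inf_{l\ge0}(\nu(ba^l)-lr)$. Then $\mu\le\nu$, $\mu(1)>-\infty$ and $\mu(ab^p)\ge r+p\mu(b)$. Moreover, $\mu$ satisfies (\ref{boundeq}) because $\phi(b)a^l=\phi(ba^{pl})$. Hence
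$$\mu(\phi(a)b)=\mu(\phi(ab^p))\ge\mu(b)+(r-(p-1)\alpha)/p.$$
Iterating, we obtain $p\bar\nu(\phi(a))\ge r-(p-1)\alpha$.

Next we use the smoothing procedure of \cite[1.3.2]{BGR}. Let $\mu$ be a filtration with $\mu=\bar\mu$, and let $\mu(b)<\infty$. Then $\mu_b(a)=\lim(\mu(ab^l)-l\mu(b))$ is a filtration with $\bar\mu_b=\mu_b\ge\mu$, for which $b$ is multiplicative and has the same value. Elements that are multiplicative for $\mu$ remain so and keep their values. If $\mu$ is $\alpha$-bounded, then so is $\mu_b$.

Consider the $\alpha$-bounded filtrations $\mu=\bar\mu\ge\nu$ for which $f$ is multiplicative with value $\bar\nu(f)$. One of them is $\bar\nu_f$, so by Zorn's lemma there is a maximal one $w$. Then $w_b=w$ whenever $w(b)<\infty$, so $w$ is a semivaluation. Its kernel is a $\phi$-stable prime that does not contain $h$. By \ref{adaptsec} it meets $S^0$ in zero, and hence it is zero.
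\end{proof}

\subsection{Ultraproducts}

\subsubsection{The setting}
Fix an ultrafilter on a set of indices $\iota$, and let $\prod$ denote the ultraproduct. Let $F_\iota$ be defectless real-valued fields with $[F_\iota:F_\iota^p]$ bounded. Let $K_\iota/F_\iota$ be function fields with transcendence bases $g_\iota$ of length $n$, and give $L_\iota=F_\iota(g_\iota)$ a real monomial valuation. Set $\calF=\prod F_\iota$. In the {\em constant case}, where the valued field $F_\iota=F$, the field $K_\iota$ and the basis $g_\iota$ do not depend on $\iota$, we also allow $\calF=F$. The field $L=\calF(g)$ is defectless. Let $\calK\subseteq\prod K_\iota$ be a finite extension of $L$ that generates $\prod K_\iota$ over $\prod L_\iota$.

Recall that an ultrapower of a field is a regular extension of it. Also, $\prod\kappa_\iota(T_1,\dots,T_n)$ is regular over $(\prod\kappa_\iota)(T_1,\dots,T_n)$ for any fields $\kappa_\iota$, see \cite{vdDS}.

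\begin{lemma}\label{ultralem}
(i) Every extension of the valuation of $L$ to $\calK$ is induced by extensions $v_\iota$ of the valuations of $L_\iota$ to $K_\iota$.

(ii) For any such $v_\iota$, the map $\gr\calK\otimes_{\gr L}\prod E(L_\iota)\to\prod E(K_\iota)$ is bijective.

(iii) An orthogonal basis of $\calK/\calK^q$ is an orthogonal basis of $K_\iota/K_\iota^q$ for almost all $\iota$. So, if an ultraproduct of Cartier operators of level $q$ preserves $\calK$, then a maximal witness in $\calK$ is maximal for almost all $v_\iota$.
\end{lemma}
\begin{proof}
(i) The fields $\calK$ and $\prod L_\iota$ are linearly disjoint over $L$, so their valuations have a common extension to $\prod K_\iota$. It is an ultraproduct of valuations, because all extensions to a normal closure are conjugate.

(ii) Take a homogeneous basis of $\gr\calK$ over $\gr L$. If $\calF=F$, then $\prod E(L_\iota)$ is an ultrapower of $E(L)=E(F)(\wt g)$, so the basis stays independent over it. Otherwise, by regularity, a linear relation over $\prod E(L_\iota)$ gives one over $(\prod E(F_\iota))[\wt g]$. Clearing denominators and taking a homogeneous component for each $\iota$, we get a relation over $\gr L$. So the map is injective.

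The field $\prod L_\iota^h$ is henselian, so it contains $L^h$, and $\calK$ generates $\prod K_\iota^h$ over it. Thus, for almost all $\iota$,
$$[E(K_\iota):E(L_\iota)]\le[K_\iota^h:L_\iota^h]\le[\calK^h:L^h]=[E(\calK):E(L)].$$
This proves surjectivity.

(iii) The ring $\gr L$ spans $\prod E(L_\iota)$ over the subfield of $q$-th powers. By (ii), the initial forms of the basis therefore span $E(K_\iota)$ over $E(K_\iota)^q$ for almost all $\iota$. Their number is $q^n[\calF:\calF^q]=[E(K_\iota):E(K_\iota)^q]$. The last claim follows from \ref{witsec}.
\end{proof}

\begin{corollary}\label{defcor}
Let $F$ be a defectless real-valued field, and let $K/F$ be a function field with a Cartier operator. Let $\nu\colon K^\times\to\Gamma$ be an Abhyankar valuation over $F$, of any rank, with coordinates $g$. Let $\theta_\iota\colon\Gamma\to\bfR$ be homomorphisms that are the identity on $\Gamma_F$, such that every positive element has positive image for almost all $\iota$. Then there are real valuations $v_\iota$ over $F$, with coordinates $g$, such that:

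(i) for each $a\in K^\times$, we have $v_\iota(a)=\theta_\iota(\nu(a))$ for almost all $\iota$;

(ii) a maximal witness for $\nu$ is maximal for almost all $v_\iota$.
\end{corollary}
\begin{proof}
Apply the constant case to the monomial valuations with $v_\iota(g)=\theta_\iota(\nu(g))$.
\end{proof}

If $\Gamma_F$ is $0$ or $\bfZ$, then $\Gamma$ is finitely generated, and the $\theta_\iota$ can be chosen either injective or with values in $\bfQ$.

\subsubsection{Directions}\label{dirsec}
Assume in addition that $\Gamma_F$ is finitely generated, and let $x$ be a real Abhyankar valuation on $K/F$. A {\em direction} at $x$ over $F$ is a real valuation $w$ on $E(K)$ that is trivial on $E(F)$. We write $A(w)$ for $A_{\wt\psi}(w)$. A direction is {\em homogeneous} if its value on an element of $\gr K$ is the minimum of its values on the homogeneous components. In that case $A(w)$ is computed by homogeneous witnesses.

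Assume that $w$ is Abhyankar over $E(F)$. Its restriction to the residue field of $x$ is then Abhyankar over $\wt F$. Hence $a\mapsto(x(a),w(\wt a))$ is an Abhyankar valuation over $F$ with values in the lexicographic plane. By Corollary~\ref{defcor} there are real Abhyankar valuations $x_\delta$ over $F$ such that, for each $a$ and almost all $\delta\to0^+$,
\begin{equation}\label{moveeq}
x_\delta(a)=x(a)+\delta w(\wt a),\qquad A_\psi(x_\delta)\le A_\psi(x)+\delta A(w).
\end{equation}
If $w(\wt z)\ne0$, we can include $z$ among the coordinates of the $x_\delta$.

\section{Extremal valuations}\label{extsec}

\subsection{The statement}

\subsubsection{Notation}
In this section $k$ is trivially valued or complete discretely valued, and $K/k$ is a function field of transcendence degree $n$. We fix a Cartier operator $\phi$ of level $p$ and write $A=A_\phi$. Valuations on $K$ are real and extend that of $k$. Fix a transcendence basis $t_1,\dots,t_n$ and set $K_i=k(t_1,\dots,t_i)$. Fix an adapted algebra $R$, generated by a finite set $\{f_a\}$ that contains the $t_i$ and is closed under inversion. This set may contain any prescribed non-zero elements.

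Let $R^j_m$ be the $K_j$-span of the monomials of degree at most $m$ in the $f_a$. Then $\dim_{K_j}R^j_m=O(m^{n-j})$. Extracting $p$-th powers from monomials and using a basis of $K_j/K_j^p$, we find $c_0$ such that
\begin{equation}\label{degeq}
\phi(R^j_m)\subseteq R^j_{m/p+c_0}.
\end{equation}
For $j\le i$, let $P^{j,i}_m$ be the space of polynomials of degree at most $m$ in $t_{j+1},\dots,t_i$ over $K_j$. For an Abhyankar valuation $y$ on $K_i$, its {\em complexity} $\cx_j(y)$ is the least $m\ge1$ such that $P_m^{j,i}$ contains coordinates of $K_i/K_j$. For a valuation on $K$ we use its restriction to $K_n$.

\subsubsection{Extremal points}
Given real parameters $\ell$ and $\lambda_a$, set
$$B(v)=\max\bigl(A(v)-\ell,\ \max\nolimits_a(\lambda_a-v(f_a))\bigr).$$
The sets $T_\veps=\{B\le\veps\}$ are compact by \ref{adaptsec}. Let $y$ be a valuation on $K_i$. A point $x\in T_\veps$ over $y$ is {\em extremal over $y$} if for every $l>i$ the following holds: $x|_{K_l}$ is maximal for domination among the restrictions to $K_l$ of the points of $T_\veps$ over $x|_{K_{l-1}}$. By compactness, any $v\in T_\veps$ over $y$ gives rise to an extremal $x$ such that $x|_{K_{i+1}}$ dominates $v|_{K_{i+1}}$.

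\begin{theorem}\label{extth}
Let $y$ be an Abhyankar valuation on $K_i$, and let $x\in T_0$ be extremal over $y$. Then $x$ is Abhyankar. For each $j\le i$, the number $\cx_j(x)$ is bounded in terms of $\cx_j(y)$, independently of $y$, $\ell$ and $\lambda_a$.
\end{theorem}

\begin{corollary}\label{replcor}
Let $\psi$ be any Cartier operator on $K$, and let $v$ satisfy $A_\psi(v)<\infty$. For every finite subset of $K$ there is an Abhyankar valuation $x$ that agrees with $v$ on it and satisfies $A_\psi(x)\le A_\psi(v)$.
\end{corollary}
\begin{proof}
By \ref{witsec} we may assume $\psi=\phi$. Take $\ell=A(v)$, $\lambda_a=v(f_a)$ and $i=0$.
\end{proof}

We prove the theorem by induction on $n$, for all $k$ and $K$ at once, and by descending induction on $i$. The case $i=n$ is trivial. So let $i<n$, and assume the corollary for smaller $n$ and the theorem for $i+1$. Set $F=K_i$, $F'=K_{i+1}$ and $d=n-i$.

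\subsection{Directions at a generic extremal point}

\subsubsection{Generic extremal points}\label{gensec}
Let $y$ be Abhyankar on $F$, and let $\veps$ lie outside the $\bfQ$-span of $\ell$, the $\lambda_a$ and $y(F^\times)$. Let $x\in T_\veps$ be extremal over $y$, and assume that $x|_{F'}$ is Abhyankar. We call such an $x$ a {\em generic extremal point}. By the theorem for $i+1$, applied with shifted parameters, $x$ is Abhyankar and $\cx_{i+1}(x)$ is bounded by a constant.

Set $E=E(K)$, $\kappa=E(F)$ and $\kappa'=E(F')$. Directions are taken over $F$, and those trivial on $\kappa'$ are called {\em horizontal}. We say that $A$ is {\em active} if $A(x)-\ell=\veps$, and that $f_a$ is active if $\lambda_a-x(f_a)=\veps$. For a direction $w$, let $\beta(w)$ be the maximum of the numbers $-w(\wt f_a)$ for the active $f_a$, and of $A(w)$ if $A$ is active.

\begin{lemma}\label{dirlem}
(i) Let $l>i$, and let $z\in K_{l-1}[t_l]$ be a coordinate of $K_l/K_{l-1}$. If $w$ is an Abhyankar direction, trivial on $E(K_{l-1})$, and $\beta(w)\le0$, then $w(\wt z)\ge0$.

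(ii) If $A$ is active, then $\beta(w)\ge0$ for every horizontal $w$.
\end{lemma}
\begin{proof}
(i) Apply \ref{dirsec} over $K_{l-1}$. By (\ref{moveeq}), the points $x_\delta$ lie in $T_\veps$. If $w(\wt z)<0$, their restrictions to $K_l$ strictly dominate that of $x$ by (L3). This contradicts extremality.

(ii) Suppose that $\beta(w)<0$. By Corollary~\ref{replcor} for $E/\kappa'$, we may assume that $w$ is Abhyankar. Then some $x_\delta$ agrees with $x$ on $F'$ and satisfies $B(x_\delta)<\veps$. Let $z\in F[t_{i+1}]$ be a coordinate. Move $x_\delta$ in any Abhyankar direction over $F$ that is negative on $\wt z$. The point stays in $T_\veps$, and (L3) again contradicts extremality.
\end{proof}

\subsubsection{Differentiation with respect to $\veps$}\label{w0sec}
Assume that $A$ is active. Choose a $\bfQ$-linear map $\theta\colon\bfR\to\bfQ$ with $\theta(\veps)=1$ that kills $\ell$, the $\lambda_a$ and $y(F^\times)$. Let $\pm w_0$ be the homogeneous directions with values $\pm\theta(x(a))$ on $\wt a$. They are Abhyankar. We have $A(\pm w_0)=\pm1$, and $w_0(\wt f_a)=-1$ for the active $f_a$. So $\beta(-w_0)=-1$.

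Let $z\in F[t_{i+1}]$ be a coordinate of minimal degree, and set $\tau=-w_0(\wt z)$. By (L2), $\theta(x(F'^\times))=\tau\bfZ$. Applied to $-w_0$, Lemma~\ref{dirlem}(ii) gives $\tau\ne0$, and then Lemma~\ref{dirlem}(i) gives $\tau>0$. Thus $x(z)\notin\bfQ\,y(F^\times)$. By (L2), the initial form of a non-zero element of $F[t_{i+1}]$ is a power of $\wt z$ times an initial form algebraic over $\kappa$.

Given any direction $w$, set $s=-w(\wt z)/\tau$. Let $w'$ be the homogeneous direction equal to $w-sw_0$ on homogeneous elements. It is horizontal, and so
\begin{equation}\label{spliteq}
0\le\beta(w')\le\beta(w)-s.
\end{equation}

\begin{lemma}\label{sharplem}
There is a constant $N$ with the following property. For every generic extremal point at which $A$ is active:

(i) $\tau\le N$;

(ii) there are homogeneous $G_2,\dots,G_d\in\gr(F'R)$, algebraically independent over $\kappa'$, such that $-w(G_b)\le N\beta(w)$ for all $b$ and all homogeneous horizontal $w$.
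\end{lemma}
\begin{proof}
It suffices to find, for any sequence $x_\iota$ of such points and any ultrafilter, a constant that works for almost all $\iota$. We may assume that the set of active $f_a$ is constant.

Step 1. {\em The limit field.} Let $\calF=\prod(F',x_\iota)$ and $\calK=K\calF\subseteq\prod K$. Since $\cx_{i+1}(x_\iota)$ is bounded, there are coordinates $g_\iota$ over $F'$ whose ultraproduct $g$ lies in $\calK$. So Lemma~\ref{ultralem} applies. The operator $\phi$ preserves $\calK=\calK^pK$, and a maximal witness $\gamma_0\in\calK$ is maximal for almost all $x_\iota$.

Set $\kappa^*=\prod\kappa'_\iota$, and let $\calE\subseteq\prod E_\iota$ be the field generated by $\kappa^*$ and $\gr\calK$. By Lemma~\ref{ultralem}, $\calE$ is the fraction field of $\kappa^*\otimes_{\gr\calF}\gr\calK$, and it is finite over $\kappa^*(\wt g)$. Generators of $\calE/\kappa^*$ give generators of $E_\iota/\kappa'_\iota$ for almost all $\iota$. The field $\calE$ is spanned by $\gr\calK$ over $\calE^p$, so it is stable under $\wt\phi$. We define $\beta$ on real valuations of $\calE/\kappa^*$ by the same formula as before.

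Any transcendence basis of $\calE/\kappa^*$ gives a transcendence basis of $E_\iota/\kappa'_\iota$ for almost all $\iota$, because $\wt g$ is algebraic over it. For $i+2\le l\le n$, choose a coordinate $z_l\in\calF[t_{i+2},\dots,t_l]$ of $K_l\calF/K_{l-1}\calF$. It follows that $z_{l,\iota}$ is a coordinate of $K_l/K_{l-1}$ for almost all $\iota$. Set $\calE_l=\kappa^*(\wt z_{i+2},\dots,\wt z_l)$.

Step 2. {\em For every real valuation $w$ of $\calE/\kappa^*$ we have $\beta(w)\ge0$. If $\beta(w)\le0$ and $w$ is trivial on $\calE_{l-1}$, then $w(\wt z_l)\ge0$.}

By Corollary~\ref{replcor} over $\kappa^*$ or $\calE_{l-1}$, a counterexample may be assumed Abhyankar. Choose coordinates for $w$ over $\kappa^*$, including $\wt z_{i+2},\dots,\wt z_{l-1}$ in the second case. Give their components the same real values as $w$ does, and apply Lemma~\ref{ultralem} to the trivially valued fields $\kappa'_\iota$. We obtain Abhyankar horizontal directions $w_\iota$ that induce $w$, with $A(w_\iota)=A(w)$ for almost all $\iota$. In the second case they are trivial on $E(K_{l-1})$. This contradicts Lemma~\ref{dirlem}.

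Step 3. {\em Proof of (i).} In the finitely generated group $\Gamma_\calK/\Gamma_\calF$, consider the values of $\gamma_0$ and of $1/f_a$ for the active $f_a$. Suppose that a homomorphism to $\bfZ$ is negative on all of them. It grades $\kappa^*\otimes\gr\calK$, and so defines a valuation of $\calE/\kappa^*$. Since $\wt\phi$ is homogeneous, this valuation has $\beta<0$, contrary to Step 2.

Hence a non-empty product of these elements has value in $\Gamma_\calF$. The direction $w_0$ at $x_\iota$ takes the value $p-1$ on $\wt\gamma_0$ and the value $1$ on each $1/\wt f_a$. So a fixed positive integer lies in $\tau_\iota\bfZ$ for almost all $\iota$.

Step 4. {\em Proof of (ii).} Choose an adapted subalgebra of $\calE$ generated by finitely many units, and let $\|w\|$ be the maximum of $|w|$ on them. By \ref{adaptsec}, the set $\calN=\{\beta\le0,\ \|w\|=1\}$ is compact, and it contains a multiple of every non-trivial $w$ with $\beta(w)\le0$. Let $\calN_l\subseteq\calN$ be the closed set of valuations trivial on $\calE_l$. Then $\calN_n=\emptyset$ and $\calN_{i+1}=\calN$.

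We claim that some non-zero $H\in\kappa^*[\wt z_{i+2},\dots,\wt z_n]$ has positive value on all of $\calN$. Suppose that $H$ is positive on $\calN_l$. By Step 2, polynomials in $\wt z_{i+2},\dots,\wt z_l$ are non-negative on $\calN_{l-1}$. A point $w\in\calN_{l-1}$ with $w(H)\le0$ is non-trivial on $\calE_l$, so it is positive on one such non-zero polynomial. By compactness, a single product $Q$ of such polynomials serves for all these $w$. Then $HQ^M$ is positive on $\calN_{l-1}$ for large $M$. The claim follows by descending induction.

For large $M$, each of the elements $G=H^M$ and $G=H^M\wt z_l$ is positive on $\calN$. Let $\calO$ be the $\kappa^*$-algebra generated by the active $\wt f_a$ and the inverses of all witnesses in $\calE$. If a non-trivial valuation of any rank is non-negative on $\calO$, its rank one coarsening has $\beta\le0$. So it is positive on $G$. Therefore $G$ is integral over $\calO$.

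An equation of integral dependence holds in almost all $E_\iota$. A horizontal $w$ has value at least $-(p-1)\beta(w)$ on each generator of $\calO$ that occurs in it, and $\beta(w)\ge0$. Hence $-w(G_\iota)\le N\beta(w)$ with $N$ independent of $\iota$. Multiplying by an element of $\kappa'_\iota$, we may assume that $G_\iota\in\gr(F'R)$. For homogeneous $w$, the inequality passes to the homogeneous components of $G_\iota$. The field generated by all these components over $\kappa'_\iota$ contains the $\wt z_{l,\iota}$, so $d-1$ of them are algebraically independent.
\end{proof}

\subsection{The degree bound}

\begin{lemma}\label{keylem}
Let $j\le i$, and let $x$ be a generic extremal point over $y$. Then $P_m^{j,i+1}$ contains a coordinate of $F'/F$ at $x$, for some $m$ bounded in terms of $\cx_j(y)$.
\end{lemma}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $\cx_j(y)$.

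Step 1. {\em The degree filtration.} Let $S_m\subset E$ be the $\kappa$-span of the initial forms of elements of $R^j_m$. Then $S=\bigcup S_m$ is a $\kappa$-algebra with fraction field $E$. For $a\in S$, let $\deg a$ be the least $m\in\bfN$ with $a\in S_m$.

The field $F$ has an orthogonal basis over $F^p$ that lies in $P^{j,i}_{m_1}$, with $m_1$ bounded. To see this, apply Lemma~\ref{ultralem}(iii) to $K_i/K_j$ along any sequence of valuations of bounded complexity, and clear denominators by $p$-th powers. The initial forms of this basis span $\kappa$ over $\kappa^p$. So (\ref{degeq}) gives
$$\wt\phi(S_m)\subseteq S_{m/p+c_1},$$
with $c_1\ge1$ bounded. Thus $-\deg$ is a $2c_1$-bounded filtration on $S$. Choose $h\in S$ as in Lemma~\ref{peaklem}. We will establish the following statement.

\medskip
$(*)$ There are a bounded $N_1$ and elements $U_1,\dots,U_d\in E$, algebraically independent over $\kappa$, with this property: for every $\eta>0$ and every $b$, there are integers $u>0$ and $0\le u'\le\eta u$ such that $U_b^uh^{u'}\in S_{N_1u}$.
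\medskip

Step 2. {\em Proof of $(*)$ when $A$ is not active.} Let $\kappa_1$ be generated over $\kappa$ by the active $\wt f_a$. Suppose that $E$ is not algebraic over $\kappa_1$. Take the least $l$ such that $E(K_l)$ is not algebraic over $\kappa_1$, and a coordinate $z_l\in K_{l-1}[t_l]$. A divisorial valuation of $E/\kappa_1$ that is negative on $\wt z_l$ contradicts Lemma~\ref{dirlem}(i). So we can choose the $U_b$ among the $\wt f_a$, with $N_1=1$.

Step 3. {\em Proof of $(*)$ when $A$ is active.} Let $G$ be one of the elements $G_b$ of Lemma~\ref{sharplem}, or $G=G_1=1$. For $U=G\wt z^{\,e}$ with $e\in\bfZ$, set $\rho(U)=-w_0(U)$. Since $w'(U)=w'(G)$, inequality (\ref{spliteq}) shows that every direction $w$ satisfies
\begin{equation}\label{maineq}
-w(U)\le N(\beta(w)-s)+s\rho(U),\qquad s\le\beta(w).
\end{equation}
By \ref{w0sec}, $G$ lies in $S'=S[1/\wt z]$. Multiplying by a power of $\wt z$, we may assume that $|\rho(G)|\le\tau$.

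We first bound the pole of $G$ along $\wt z=0$. Fix an integer $M\ge c_1+2\deg\wt z$, and filter $S'$ by the spaces $S'_m=\wt z^{\,-m}S_{Mm}$. Then $S'_1$ contains $\wt z^{\,\pm1}$ and all $\wt f_a$, and $\wt\phi(S'_m)\subseteq S'_{\lceil m/p\rceil+1}$. So the corresponding filtration $\nu'$ is $4$-bounded. Any valuation $w$ provided by Lemma~\ref{peaklem} for $\nu'$ is a direction with $\beta(w)\le4$ and $|s|\le1/\tau$. By (\ref{maineq}), it satisfies
$$-w(G)\le e_0:=N(4+1/\tau)+1.$$
Set $e=\lceil e_0\rceil+1$ and $U=G\wt z^{\,e}$. Applying Lemma~\ref{peaklem} to $G^ah$, we get $\bar\nu'(G^ah)>-ae$ for all large $a$. Hence $(U^ah)^l\in S$ for large $l$. Since $|\rho(U)-e\tau|\le\tau\le N$, we have
$$N\le\rho(U)\le N':=4N^2+5N.$$

Next we bound the degree. As $\rho(U)\ge N$ and $s\le\beta(w)$, inequality (\ref{maineq}) gives $-w(U)\le\rho(U)\beta(w)$ for all directions $w$. Apply Lemma~\ref{peaklem} to the filtration $\nu=-\deg$ and the element $Q=(U^ah)^lh$. The resulting direction has $\beta(w)\le2c_1$, so
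$$-\bar\nu(Q)\le2c_1N'al+(l+1)\deg h.$$
For $a>2\deg h$, a large power of $Q$ has the form $U^uh^{u'}$, has $u'\le2u/a$, and lies in $S_{(2c_1N'+1)u}$. The $d$ elements $U$ obtained in this way are algebraically independent over $\kappa$. This proves $(*)$.

Step 4. {\em Counting over $\kappa$.} Let $\kappa^a$ be the algebraic closure of $\kappa$ in $E$. Choose a valuation $\mu$ of $E/\kappa$ with value group $\bfZ^d$ such that the $\mu(U_b)$ are linearly independent. Take $H_b=U_b^{u_b}h^{u'_b}$ as in $(*)$. For small $\eta$, the $\mu(H_b)$ span a sublattice of finite index at least $\frac12\prod u_b$. The values of $S$ generate $\bfZ^d$, so each coset of the sublattice contains the value of some $\zeta\in S$. Fix one $\zeta$ for each coset.

For large $M$, the products $\zeta\prod H_b^{e_b}$ with $0\le e_b\le M/(2dN_1u_b)$ lie in $S_M$ and have distinct values. Hence at least $\frac12(M/2dN_1)^d$ initial forms of elements of $R^j_M$ are linearly independent over $\kappa^a$.

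Step 5. {\em Counting inside $\kappa^a$.} Set $\kappa_0=E(K_j)$ and $r=i-j$. Suppose that $m\ge\cx_j(y)$ and that $P_m^{j,i+1}$ contains no coordinate of $F'/F$. Let $V$ be the $\kappa_0$-span of its initial forms. Then $V\subset\kappa^a$, and $\dim V\ge m^{r+1}/(r+1)!$ by Lemma~\ref{orthlem}. The space $V$ contains $1$ and a transcendence basis of $\kappa^a/\kappa_0$.

Choose a $\bfZ^r$-valued valuation of $\kappa^a/\kappa_0$ with independent values on that basis. The set $\Lambda$ of values of $V$ has an $r$-dimensional convex hull. A triangulation with vertex set $\Lambda$ has at least $|\Lambda|-r\ge|\Lambda|/(r+1)$ maximal simplices. The interior of the $l$-fold dilate of each of them contains at least $\binom{l-1}{r}$ sums of $l$ elements of $\Lambda$. Some graded piece of $V$ has dimension at least $\dim V/|\Lambda|$. Multiplying it by products of $l$ elements of $V$, we obtain
$$\dim V^{l+1}\ge\frac{\dim V}{r+1}\binom{l-1}{r}.$$

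Multiply a basis of $V^{l+1}$ by the elements of Step 4, taken for $M=lm$. The products are linearly independent over $\kappa_0$, and they lie in the span of the initial forms of $R^j_{(2l+1)m}$. So, for large $l$ and a constant $C$ depending only on $R$,
$$\frac{\dim V}{r+1}\binom{l-1}{r}\cdot\frac12\Bigl(\frac{lm}{2dN_1}\Bigr)^d\le\dim_{K_j}R^j_{(2l+1)m}\le C(lm)^{r+d}.$$
Letting $l\to\infty$, we see that $\dim V/m^r$ is bounded. Hence $m$ is bounded.
\end{proof}

\subsection{End of the proof}

\subsubsection{Approximation on the line}
It remains to approach an arbitrary extremal point by generic ones. The estimate (\ref{greeneq}) below is a Frobenius analogue of Demailly's approximation of plurisubharmonic functions.

\begin{lemma}\label{approxlem}
Let $x\in T_0$ lie over an Abhyankar valuation $y$ on $F$. Then there is a sequence of valuations $x_\iota$ over $y$, with $\limsup B(x_\iota)\le0$, whose restrictions to $F'$ are Abhyankar and converge to $y'=x|_{F'}$.
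\end{lemma}
\begin{proof}
We may assume that $y'$ is not Abhyankar, so that $y$ is non-trivial. Since $A(x)<\infty$, the operator $\phi$ extends continuously to the completion $\wh K$. Let $S\subset\wh K$ be the image of $FR\otimes_F\wh F$, and let $S_m$ be the $\wh F$-span of $R^i_m$. Then (\ref{dualeq}) and (\ref{degeq}) hold for $S$. Since $\wh F=F\otimes_{F^p}\wh F^p$, the operator $\phi$ and the formula (\ref{dualeq}) also extend to $FR\otimes_F\wh F$. The kernel of the map to $S$ is $\phi$-stable, so it is generated by an idempotent. Therefore $S$ is flat over $\wh F[t_{i+1}]$, and $y'$ is not a rigid point of the line.

Fix $\delta_0\in(0,1)$. We claim that every rigid point $x'$ of $(\operatorname{Spec}S)^{\rm an}$ close enough to $x$ satisfies
\begin{equation}\label{greeneq}
x'(a)\ge x(a)-\delta_0\deg a\qquad\text{for all }a\in S.
\end{equation}
Let $D(M)$ be the supremum of $x-x'$ on $S_M\setminus\{0\}$. By (\ref{dualeq}) and (\ref{boundeq}), there is a constant $C$ such that $D(C+pM)\le pD(C+M)+C$ for all $M\ge0$ and all $x'$ near $x$. Given $m$, we have $D(C+m)\le\delta_0$ for $x'$ close enough to $x$, because $S_{C+m}$ is finite-dimensional over $\wh F$. Then $D(C+p^lm)\le p^l(1+C)$ for all $l$. This proves the claim when $m\ge p(1+C)/\delta_0$.

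Rigid points are dense, so such an $x'$ exists. By (L1) there is $z\in F[t_{i+1}]$ with $x'(z)<x(z)$. For $\delta\ge0$ define a filtration on $S$ by
$$\nu_\delta(a)=\sup\Bigl\{\min\nolimits_l\bigl(x(a_l)-\delta\deg a_l\bigr)\ \Big|\ a=\sum a_l\Bigr\}.$$
It is $(A(x)+2c_0\delta)$-bounded. Collecting the terms of degree greater than $\deg a$, we may assume $\deg a_l\le\deg a$ in the definition. So $\bar\nu_\delta(z)$ is a Lipschitz function of $\delta$. It equals $x(z)$ at $0$, and it is at most $x'(z)$ at $\delta_0$ by (\ref{greeneq}).

Choose $\delta\le\delta_0$ with $\bar\nu_\delta(z)\notin\bfQ\,y(F^\times)$. Lemma~\ref{peaklem}, with $h=1$, gives a valuation $w\ge x-\delta\deg$ such that $w(z)=\bar\nu_\delta(z)$ and $A(w)\le A(x)+2c_0\delta$. It lies over $y$, and $z$ is a coordinate for $w|_{F'}$. As $\delta_0\to0$, every limit point of $w|_{F'}$ is dominated by $y'$, so it equals $y'$ by (L1).
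\end{proof}

\begin{proof}[Proof of Theorem~\ref{extth}]
Let $y'=x|_{F'}$, and take $x_\iota$ as in Lemma~\ref{approxlem}. Choose $\veps_\iota\to0$ as in \ref{gensec} with $B(x_\iota)\le\veps_\iota$. Choose points of $T_{\veps_\iota}$, extremal over $y$, whose restrictions $y'_\iota$ to $F'$ dominate those of the $x_\iota$. By (L1) they are generic extremal points. Their limit points lie in $T_0$ and dominate $y'$ on $F'$. Since $x$ is extremal, $y'_\iota\to y'$.

Finite-dimensional normed spaces over $k$ have orthogonal bases. So Lemmas~\ref{keylem} and \ref{limitlem}, with $j=0$, show that $y'$ is Abhyankar. Now Lemma~\ref{orthlem} applies to $y'$, and the same two lemmas bound $\cx_j(y')$ in terms of $\cx_j(y)$ for every $j\le i$. The point $x$ is extremal over $y'$, so the theorem for $i+1$ completes the proof.
\end{proof}

\section{Splitting at all valuations}\label{splitsec}

\subsection{The statement}

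\subsubsection{Two situations}\label{sitsec}
Let $\psi$ be a Cartier operator of level $q$ on a function field $K/k$. Let $f\in K^\times$ and $c\in\bfQ_{\ge0}$. Set $\sigma=c(q-1)$ and $W(v)=A_\psi(v)-c\,v(f)$, and fix $r\ge1$ with $r\sigma\in\bfZ$. We consider two situations.

(Aff) The field $k$ is trivially valued. We are given a normal finitely generated $k$-algebra $R$ with fraction field $K$, such that $\psi(R)\subseteq R$ and $f\in R$. We assume that $W\ge0$ on the real valuations that are non-negative on $R$.

(Prop) The field $k$ is complete discretely valued, $R$ is its ring of integers, and $f\in k$. The field $K$ is the function field of a normal proper $k$-variety $X$ with $\psi(\calO_X)\subseteq\calO_X$. We assume that $W$ attains its minimum on the real valuations extending that of $k$, and that this minimum is $0$.

In both situations, $Z$ denotes the zero locus of $W$ in the indicated set of real valuations.

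\begin{theorem}\label{splitth}
In both situations, every valuation $\nu$ of $K$, of any rank, that is non-negative on $R$ has a witness $\gamma$ with $\nu(\gamma)\ge\sigma\nu(f)$.
\end{theorem}

\subsection{The proof}
We say that $\nu$ {\em fails} if it has no such witness. This means that
\begin{equation}\label{faileq}
q\,\nu(\psi(b))>\nu(b)-\sigma\nu(f)\qquad\text{for all }b\ne0.
\end{equation}

\subsubsection{Refinements}\label{refsec}
Suppose that $\nu_1$ has a maximal witness $\gamma_0$ of value $\sigma\nu_1(f)$. It is Abhyankar by Lemma~\ref{abhlem}. For a maximal witness $\gamma$, let $u_\gamma$ be the residue of $f^{r\sigma}/\gamma^r$. Call a real valuation $w$ of the residue field {\em non-positive} if $w(u_\gamma)\ge0$ for all maximal $\gamma$. In terms of the residual operator of \ref{redsec}, this says that $r(q-1)A(w)\le w(u_{\gamma_0})$.

By Corollary~\ref{replcor}, a non-positive $w$ can be replaced by a non-positive Abhyankar valuation with the same values on any given finite set. Its composite with $\nu_1$ is an Abhyankar valuation $\nu'$ such that $\nu'(\gamma)\le\sigma\nu'(f)$ for all witnesses. By Corollary~\ref{defcor}, there is then a real Abhyankar valuation with $W\le0$ that has the rational rank of $\nu'$ and the same signs on any given finite set.

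\subsubsection{The choice of a minimizer}\label{choicesec}
In (Aff), suppose that some valuation fails. Choose a failing $\nu$ with no failing proper coarsening; it is non-trivial. Let $(O,\gtm)$ be the local ring of $R$ at its center. Let $k'\subset O$ be the field generated over $k$ by elements of $R$ that lift a transcendence basis of $O/\gtm$.

The finest proper coarsening $\nu_1$ of $\nu$ does not fail. Since $\nu$ fails, $\nu_1$ has a maximal witness of value $\sigma\nu_1(f)$, and $\nu$ induces a non-positive valuation on its residue field. Apply \ref{refsec} over $k'$, keeping the signs of generators of $R$ and of $\gtm$. We obtain an Abhyankar point of $Z$ that dominates $O$.

In (Prop), set $O=R$, and let $k'$ be its residue field. By Corollary~\ref{replcor}, again $Z$ has an Abhyankar point that dominates $O$.

In both cases, let $x$ be such a point of maximal rational rank. By \ref{refsec}, its residue field has no non-trivial non-positive valuation over $k'$. So no valuation of that field over $k'$, of any rank, is positive on all $u_\gamma$. Hence there are maximal witnesses $\gamma_1,\dots,\gamma_s$ and a polynomial $P$ over $k'$ without constant term such that
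\begin{equation}\label{uniteq}
P(u_{\gamma_1},\dots,u_{\gamma_s})=1.
\end{equation}

\subsubsection{An operation on modules}\label{opsec}
Let $I$ run over the elements of $\bfN^s$ with $1\le|I|\le r\deg P$. For these $I$, and also for $I=0$, set
$$b_I=f^{\lfloor\sigma|I|\rfloor}\gamma^{-I},\qquad\alpha_I=\sigma|I|-\lfloor\sigma|I|\rfloor.$$
For $I\neq0$, obtain $I^-$ by subtracting $1$ from a non-zero entry, say the $l$-th. Set $k_I=\lfloor\sigma|I|\rfloor-\lfloor\sigma|I^-|\rfloor\ge0$, so that $f^{k_I}b_{I^-}=\gamma_lb_I$. For a family $J=(J_I)_{I\ne0}$ of finitely generated $O$-submodules of $K$, define
$$J_0=\sum_{I\ne0,\ \alpha_I=0}J_I,\qquad\Phi(J)_I=\psi\bigl(f^{k_I}J_I^{q-1}J_{I^-}\bigr).$$
This operation has two properties.

(a) Let $h\in K^\times$. If each $J_I$ contains an element with the same initial form at $x$ as $hb_I$, then so does each $\Phi(J)_I$. Indeed, by (\ref{uniteq}) the hypothesis also holds for $I=0$. So $f^{k_I}J_I^{q-1}J_{I^-}$ contains an element $(hb_I)^q\gamma_l(1+\eta)$ with $x(\eta)>0$. Finally, $x(\psi(\gamma_l\eta))>0$ because $\gamma_l$ is maximal.

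(b) For a valuation $\nu$ that is non-negative on $O$, set $\mu(J)=\min_I(\nu(J_I)+\alpha_I\nu(f))$. Since $k_I+\alpha_I-\alpha_{I^-}=\sigma$, every $b\in f^{k_I}J_I^{q-1}J_{I^-}$ satisfies
$$\nu(b)-\sigma\nu(f)\ge q\bigl(\mu(J)-\alpha_I\nu(f)\bigr).$$
Hence $\mu(\Phi(J))\ge\mu(J)$ for $\nu=x$. If $\nu$ fails and $J\ne0$, then $\mu(\Phi(J))>\mu(J)$ by (\ref{faileq}). So the existence of a non-zero family with $J\subseteq\Phi(J)$ excludes failure.

\subsubsection{Passage to the limit}
In (Aff), set $J_I^0=O$, and choose $h\ne0$ with $hb_I\in O$ for all $I$. In (Prop), set $h=1$, and choose an effective Weil divisor $D$ such that $V=H^0(X,\calO(D))$ contains all $b_I$. Then define the lattices
$$J^0_I=\{a\in V\ |\ x(a)+\alpha_Ix(f)\ge0\}.$$
In both cases $hb_I\in J_I^0$ and $\Phi(J^0)\subseteq J^0$. In (Prop), the inclusion follows from (b) and from $\psi(\calO(qD))\subseteq\calO(D)$.

The families $J^l=\Phi^l(J^0)$ decrease. By (a), there is $N$ such that no $J^l$ lies in $\gtm^NJ^0$. The operation $\Phi$ extends to modules over the completion $\wh O$: in (Aff) we have $\wh O=O\otimes_{O^q}\wh O^q$, and in (Prop) we have $\wh O=O$. Set $J=\bigcap_l\wh OJ^l$. By Chevalley's lemma, for each $M$ we have $\wh OJ^l\subseteq J+\gtm^M\wh OJ^0$ for large $l$. So $J\ne0$. Since $\Phi$ is $\gtm$-adically continuous and submodules are closed, we also get $J\subseteq\Phi(J)$. By (b), this proves Theorem~\ref{splitth} in (Prop).

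\subsubsection{Descent to the henselization}
In (Aff), let $e_1,\dots,e_m$ generate $O$ over $O^q$. The inclusion $J\subseteq\Phi(J)$ says that each generator of $J_I$ equals $\sum a_l\psi(e_l)$, where $\sum a_l^qe_l$ is a linear combination of the products that generate $f^{k_I}J_I^{q-1}J_{I^-}$. This is a finite system of polynomial equations over $O$, whose unknowns are the generators and the coefficients. By Artin's approximation theorem \cite{Artin}, a solution in $\wh O$ can be approximated by solutions in the henselization $O^h$. So there is a non-zero family of ideals of $O^h$ with $J\subseteq\Phi(J)$.

Let $O_\nu$ be the valuation ring of the failing valuation $\nu$ of \ref{choicesec}. The ring $O^h$ is a domain algebraic over $O$, so it embeds into the henselization $O^h_\nu$. The latter has the same value group as $O_\nu$ and equals $O_\nu\otimes_{O_\nu^q}(O_\nu^h)^q$. Hence (\ref{faileq}) still holds on its fraction field. This contradicts (b), and completes the proof of Theorem~\ref{splitth}.\qed

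\section{Main results}\label{mainsec}

\subsection{Finiteness}

\begin{theorem}\label{polyth}
In both situations of \ref{sitsec}, the set $Z$ is polyhedral.
\end{theorem}
\begin{proof}
We first show that finitely many sets $\Sigma_g$ cover $Z$. Otherwise, there is an ultrafilter on $Z$ that contains the complements of all $\Sigma_g$. It defines a valuation $\nu$ on $K$ with values in an ultrapower of $\bfR$. By Theorem~\ref{splitth}, some witness $\gamma$ satisfies $\nu(\gamma)\ge\sigma\nu(f)$. Since $W$ vanishes on $Z$, the witness $\gamma$ is maximal for almost all $v\in Z$, and for $\nu$.

Choose $b_1,\dots,b_N\in K$ lifting a $p$-basis of the residue field of $\nu$ and a basis of $\Gamma_\nu/p\Gamma_\nu$. By Lemma~\ref{abhlem}, the monomials $b^I$ with exponents less than $q$ form a $\nu$-orthogonal basis of $K/K^q$. Let $\psi_b=\psi(h\,\cdot)$ be the operator that sends $1$ to $1$ and the other monomials to $0$. Both $1$ and $\gamma/h$ are maximal witnesses of $\psi_b$ for $\nu$. So $\nu(\gamma)=\nu(h)$, and $A_{\psi_b}(v)=0$ for almost all $v$.

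Fix such a $v$. If $a=\sum a_I^qb^I$, then $a_I=\psi_b(b^{-I}a)$, so $v(a_I^qb^I)\ge v(a)$. Thus the monomials $b^I$ are $v$-orthogonal over $K^q$. The field $E(k)(\wt b)$ therefore has degree at least $[K:K^q]=q^n[E(k):E(k)^q]$ over its $q$-th powers, where $n=\mathrm{tr.deg.}\,K/k$. So it has transcendence degree $n$ over $E(k)$. This shows that almost every $v$ lies in $\Sigma_g$ for one of the finitely many $n$-element subsets $g$ of $b$, a contradiction.

Now fix $g$. By the constant case of Lemma~\ref{ultralem}(iii), every ultrafilter on $\Sigma_g$ has a witness that is maximal almost everywhere. Hence a finite set of witnesses contains a maximal one at each point of $\Sigma_g$. The set $Z\cap\Sigma_g$ is cut out by the inequalities $v(f^{r\sigma}/\gamma^r)\ge0$ for these witnesses and, in (Aff), by the inequalities $v\ge0$ on generators of $R$.
\end{proof}

\subsection{Log canonical pairs}

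\begin{proof}[Proof of Theorem~\ref{lcth}]
We may assume that $X=\operatorname{Spec}R$, that $\Delta_0$ corresponds to an operator $\psi$ preserving $R$, and that $D=\operatorname{div}(f)$. Then $A_{X,\Delta}=W$. Suppose that $W(v)<0$ for a real valuation $v\ge0$ on $R$. By Corollaries~\ref{replcor} and \ref{defcor}, we may assume that $v$ is Abhyankar with rational values. Then $v$ is divisorial, contrary to the hypothesis. So we are in the situation (Aff), and Theorem~\ref{polyth} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pureth}]
If $Y$ exists, then every valuation centered on $X$ has a center on $Y$, and hence a witness of non-negative value. So the pair is log canonical.

Conversely, assume that it is log canonical, and cover $X$ by finitely many affine charts as above. By Theorem~\ref{splitth} and the quasi-compactness of the Riemann--Zariski space, each chart has finitely many witnesses such that every valuation centered on it is non-negative on one of them. Choose a normal proper birational model $Y$ on which all these witnesses define morphisms to $\mathbf{P}^1$. Given $y\in Y$, take a valuation with center $y$ and one of the chosen witnesses $\gamma$ of non-negative value. Then $\gamma\in\calO_{Y,y}$ and $\psi(\gamma)=1$.
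\end{proof}

\subsection{Calabi--Yau varieties}

\subsubsection{The operator of a form}
Keep the notation of Theorem~\ref{cyth}, normalize by $v(\pi)=1$, and choose $q$ with $m\mid q-1$. The section $\eta=\omega\wedge(d\pi)^{\otimes m}$ trivializes the $m$-th power of the determinant of the sheaf of absolute differentials of $X$. Let $\psi(a)$ be the image of $a\eta^{(1-q)/m}$ under the trace of the $q$-th power Frobenius. Then $\psi$ generates the sheaf of Cartier operators of level $q$ on $\calO_X$. The {\em log discrepancy function of $\omega$} is $A_\psi$.

Consider the divisorial point given by a component $E$, of multiplicity $N$, of the special fiber of a regular model. The value of $A_\psi$ there is $(m+\operatorname{ord}_E\omega)/(mN)$. So $mA_\psi$ extends the weight function of \cite{MN} on divisorial points.

\begin{proof}[Proof of Theorem~\ref{cyth}]
The variety $X$ is covered by spectra of adapted algebras. By \ref{adaptsec}, the sets $\{A_\psi\le\alpha\}$ are closed in the compact space $X^{\rm an}$. So $A_\psi$ attains its minimum $\alpha_0$ on a non-empty compact set $Z$. By Corollary~\ref{replcor}, $Z$ contains an Abhyankar point.

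Apply Corollary~\ref{defcor} to any Abhyankar point $x\in Z$, with $\theta_\iota$ tending to the inclusion of its value group into $\bfR$. We obtain valuations $v_\iota\to x$ with $A_\psi(v_\iota)=\theta_\iota(\alpha_0)$. If $\alpha_0$ were irrational, we could make these values smaller than $\alpha_0$. So $\alpha_0\in\bfQ$. Taking $\theta_\iota$ with rational values, we see that $x$ is a limit of divisorial points of $Z$.

Now set $c=|\alpha_0|$ and $f=\pi^{\pm1}$, with the sign of $\alpha_0$. We are in the situation (Prop), so $Z$ is polyhedral by Theorem~\ref{polyth}. In particular all its points are Abhyankar. Hence divisorial points are dense in $Z$, and $Z=\Sk(X,\omega)$.
\end{proof}

\begin{thebibliography}{dFKX17}

\bibitem[Art69]{Artin} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem[Ber90]{Berk} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

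\bibitem[BGR84]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[BMS08]{BMS} M.~Blickle, M.~Musta\c{t}\u{a} and K.~Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008), 43--61.

\bibitem[Can17]{Canton} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[CP19]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

\bibitem[CTT16]{CTT} A.~Cohen, M.~Temkin and D.~Trushin, \emph{Morphisms of Berkovich curves and the different function}, Adv. Math. \textbf{303} (2016), 800--858.

\bibitem[Dat17]{Datta} R.~Datta, \emph{Frobenius splitting of valuation rings and $F$-singularities of centers}, arXiv:1707.01649.

\bibitem[dFKX17]{dFKX} T.~de Fernex, J.~Koll\'ar and C.~Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017), 103--129.

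\bibitem[DS15]{DS} R.~Datta and K.~Smith, \emph{Valuations and Frobenius}, arXiv:1507.06009.

\bibitem[Duc12]{Ducros} A.~Ducros, \emph{Espaces de Berkovich, polytopes, squelettes et th\'eorie des mod\`eles}, Confluentes Math. \textbf{4} (2012); erratum, \textbf{5} (2013).

\bibitem[HW02]{HW} N.~Hara and K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002), 363--392.

\bibitem[Ked11]{Kedlaya} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, IV}, Compos. Math. \textbf{147} (2011), 467--523.

\bibitem[KS06]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006, 321--385.

\bibitem[Kuh10]{Kuhlmann} F.-V.~Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. \textbf{362} (2010), 5697--5727.

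\bibitem[MN15]{MN} M.~Musta\c{t}\u{a} and J.~Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. \textbf{2} (2015), 365--404.

\bibitem[Oko96]{Okounkov} A.~Okounkov, \emph{Brunn--Minkowski inequality for multiplicities}, Invent. Math. \textbf{125} (1996), 405--411.

\bibitem[Tem13]{Teminsep} M.~Temkin, \emph{Inseparable local uniformization}, J. Algebra \textbf{373} (2013), 65--119.

\bibitem[Tem14]{Temforms} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, arXiv:1410.3079.

\bibitem[vdDS84]{vdDS} L.~van den Dries and K.~Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984), 77--91.

\end{thebibliography}

\end{document}
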